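\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bc}{b_{\mathrm{conv}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\parag}[1]{\vspace{2mm}\noindent{\bf #1} }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Blocking the Diagonals of a Convex Polygon:\\ Superlinear and Subquadratic Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many points does it take to block all segments between $n$ points in convex position? The known bounds were $\Omega(n\log n)$ and $O(n^2)$. We show that neither has the correct exponent. For an absolute constant $c>0$ and every sufficiently large $n$:

(a) Every set of $n$ points in convex position requires at least $n^{1+c}$ blockers. The proof uses a derivative test to show that a cheaply blocked set has many points on a conic, and a second derivative test to rule out conics.

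(b) There are $n$ points on a parabola that are blocked by at most $n^{2-c}$ points. In particular, convex position does not force a quadratic number of blockers.
\end{abstract}

\section{Introduction}

A set $Q\subset\R^2$ \emph{blocks} a finite set $P\subset \R^2$ if every open segment between two points of $P$ contains a point of $Q$. We write $b(P)$ for the minimum size of such a set $Q$. The blocking problem asks for $\min b(P)$ over all sets of $n$ points with no three on a line. It was studied by Matou\v{s}ek \cite{Mat}, by Dumitrescu, Pach, and T\'oth \cite{DPT}, and by P\'or and Wood \cite{PW}, who related it to the big-line-big-clique conjecture. Dumitrescu, Pach, and T\'oth proved a lower bound of $(25/8-o(1))n$. Pach \cite{Pach} constructed sets with no three points on a line and only $ne^{O(\sqrt{\log n})}$ distinct midpoints. Thus, the answer is $n^{1+o(1)}$.

Far less is known in the most natural special case. A set is in \emph{convex position} if it is the vertex set of a strictly convex polygon. Let $\bc(n)$ be the minimum of $b(P)$ over all sets of $n$ points in convex position. A short weighting argument gives the following bound (see \cite{DPT,Mat,PW}).

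\begin{theorem}\label{th:old}
We have that $\bc(n)=\Omega(n\log n)$.
\end{theorem}

In the other direction, the standard candidates all require a quadratic number of blockers. Poonen and Rubinstein \cite{PR} showed that at most seven diagonals of a regular polygon meet at an interior point other than the center, so a regular $n$-gon requires $\Omega(n^2)$ blockers. Erd\H os, F\"uredi, and Fishburn \cite{EFF} showed that every convex $n$-gon has $\Omega(n^2)$ distinct midpoints, so Pach's approach cannot work. We are not aware of an earlier improvement of Theorem \ref{th:old}, or of a subquadratic construction. This left two questions. Is $\bc(n)=n^{1+o(1)}$, as in the general problem? Or is $\bc(n)=\Theta(n^2)$, as the examples suggest? We answer both in the negative.

\parag{Our first result: a lower bound.} Convex position forces a polynomial gain.

\begin{theorem}[Many blockers]\label{th:lower}
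There exists $c>0$ such that $\bc(n)\ge n^{1+c}$ for every sufficiently large $n$.
\end{theorem}

Two examples show what a proof must overcome. First, one can place $n$ points on each of two arcs of a circle so that $2n-1$ points block all $n^2$ segments between the arcs (see Section \ref{sec:first}). Second, all \emph{lines} spanned by a regular $n$-gon pass through $n$ points at infinity. Thus, it matters that every pair is blocked and that blockers lie between the endpoints.

\parag{Our second result: a construction.} The quadratic bound also fails by a power of $n$.

\begin{theorem}[Few blockers]\label{th:upper}
There exists $c>0$ such that, for every sufficiently large $n$, some set $P$ of $n$ points on the parabola $y=x^2$ satisfies $b(P)\le n^{2-c}$.
\end{theorem}

The construction uses number fields of large degree in which many primes split. This idea comes from OpenAI's disproof of the unit distance conjecture \cite{OAI,Alon}, and Pohoata \cite{Poh} applied it to the Elekes--R\'onyai problem. In our setting it is not enough to find many coincidences, since almost every pair must take part in one. We achieve this with a second moment argument.

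\parag{Our technique.} The proof of Theorem \ref{th:lower} has parallels with the strategy that Aldape, Liu, Pylypovych, Sheffer, and Vo \cite{ALPSV} used for distinct distances between curves. By the Elekes--Szab\'o theorem \cite{ES12,RSdZ}, many coincidences between points on algebraic curves force a function to have a special form. Differentiating the special form gives an identity, which can be solved to list all the exceptional configurations.

A convex polygon need not have many vertices on any curve of bounded degree, so we first have to find such a curve. As in the works of Solymosi \cite{Sol}, Solymosi and Zahl \cite{SZ}, and Konyagin, Passant, and Rudnev \cite{KPR}, we use the order of the points and restrict attention to tuples of nearby vertices. The closest of these results is Solymosi's: a set in convex position that spans few directions has many points on a conic. There the third set lies on the line at infinity, while our blockers are arbitrary. We replace the special form with the following notion.

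Let $V,W\subset(\C^2)^5$ be irreducible varieties, whose points we write as $x=(a_1,\ldots,a_5)\in V$ and $y=(b_1,\ldots,b_5)\in W$. Let $Z$ be either $\C^2$ or an irreducible curve in $\C^2$. We say that $(V,W,Z)$ is a \emph{perspective family} if it satisfies:
\begin{enumerate}[noitemsep,topsep=1pt,label=(P\arabic*)]
\item For generic $(x,y)\in V\times W$, no three of the ten points are collinear, and the five lines $a_ib_i$ meet at a point $q(x,y)\in Z$ that is not one of the ten points.
\item The maps $(x,y)\mapsto(x,q)\in V\times Z$ and $(x,y)\mapsto(y,q)\in W\times Z$ are dominant.
\item For every $i\ne j$, as $x$ varies in $V$, the lines $a_ia_j$ do not all pass through one point of the projective plane.
\end{enumerate}

\begin{lemma}[Derivative test for perspective families]\label{le:perspective}
Let $(V,W,Z)$ be a perspective family.\\[1mm]
(a) At least one of the ten maps $a_i:V\to\C^2$ and $b_i:W\to\C^2$ is not dominant.\\[1mm]
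(b) If none of the five maps $a_i$ is dominant, then $Z$ is a curve.
\end{lemma}

Part (a) places many vertices on a curve, and part (b) then places many blockers on a curve. The Elekes--Szab\'o theorem leaves one exceptional configuration: a conic and a line. In this configuration, many vertices have a multiplicative structure that depends on the line. Repeating the argument among these vertices produces a second line. The derivative test of \cite{ALPSV}, which goes back to Elekes and R\'onyai \cite{ER}, shows that the two structures are incompatible.

\parag{Open problems.} Our results do not determine the exponent of $\bc(n)$, and we do not compute the constants $c$. The main remaining question is
\begin{quote}
\emph{Does $\log\bc(n)/\log n$ converge, and if so, to which number in $(1,2)$?}
\end{quote}
We do not know the answer even for points on a conic. It would also be interesting to know whether conics are optimal among all convex curves.

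\parag{Paper structure.} Section \ref{sec:prelim} collects the results that we cite. Section \ref{sec:first} contains three elementary lemmas about chords. In Section \ref{sec:tests}, we prove Lemma \ref{le:perspective} and apply the derivative test to conics. Section \ref{sec:construction} contains the proof of Theorem \ref{th:upper} and can be read on its own. In Section \ref{sec:lower}, we prove Theorem \ref{th:lower}.

\section{Algebraic and combinatorial preliminaries}\label{sec:prelim}

All varieties are complex. A variety has \emph{complexity} at most $D$ if it is defined by at most $D$ polynomials of degree at most $D$. In a fixed dimension, a variety of bounded complexity has a bounded number of irreducible components, each of bounded complexity. The Zariski closure of its image under a rational map of bounded degree also has bounded complexity. For example, see \cite{BGT}.

A property holds at a \emph{generic} point of an irreducible variety if it holds outside a proper subvariety. A rational map between irreducible varieties is \emph{dominant} if its image is Zariski dense. In this case, the image of every dense open set contains a dense open set, and the differential is surjective at a generic point. More generally, the dimension of the image of a rational map equals the generic rank of its differential.

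We use two theorems of Raz, Sharir, and de Zeeuw \cite{RSdZ}, which strengthen results of Elekes and Szab\'o \cite{ES12,ES13}.

\begin{theorem}\label{th:ES}
Let $F\in\C[x,y,z]$ be irreducible of degree $d$, with no first partial derivative identically zero. Then one of the following holds.\\[1mm]
(i) For all $A,B,C\subset\C$ of size at most $N$, the polynomial $F$ has $O_d(N^{11/6})$ zeros in $A\times B\times C$.\\[1mm]
(ii) Near a generic point, the surface $F=0$ is defined by an equation $\varphi_1(x)+\varphi_2(y)+\varphi_3(z)=0$, where the $\varphi_i$ are analytic with analytic inverses.
\end{theorem}

\begin{theorem}\label{th:triples}
Let $C_1,C_2,C_3\subset\C^2$ be irreducible curves of degree at most $d$, not necessarily distinct. Let $S_i\subset C_i$ have size at most $N$. Then $S_1\times S_2\times S_3$ contains $O_d(N^{11/6})$ collinear triples of distinct points, unless $C_1\cup C_2\cup C_3$ is contained in a curve of degree at most three.
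\end{theorem}

We also need the Balog--Szemer\'edi--Gowers theorem (see \cite[Chapter 2]{TV}).

\begin{theorem}\label{th:BSG}
Let $X\subset\R\setminus\{0\}$ have size at most $N$ and let $K\ge2$. Assume that some $N^2/K$ pairs of $X\times X$ have at most $KN$ distinct products. Then there exists $X'\subset X$ with $|X'|\ge K^{-O(1)}N$ and $|X'\cdot X'|\le K^{O(1)}N$.
\end{theorem}

\section{First observations about chords}\label{sec:first}

Let $\Gamma$ be a curve defined by an irreducible real polynomial $F$. A \emph{convex arc} of $\Gamma$ is a subset that is the graph of a smooth function over an open interval, such that the second derivative of the function and the partial derivative $F_y$ never vanish on it. If $\Gamma$ is not a line, then its real part is a union of convex arcs and points, whose number is bounded in terms of $\deg F$. Indeed, cut the curve along the vertical lines through its singular points, vertical tangencies, and inflection points, and along its vertical asymptotes.

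\begin{lemma}\label{le:cubic}
Let $a,b$ be distinct points of a convex arc of a curve $\Gamma$ of degree at most three. Then the open segment $ab$ does not meet $\Gamma$.
\end{lemma}
\begin{proof}
Set $g(s)=F(a+s(b-a))$, so $g(0)=g(1)=0$. The sign of $F_y$ is constant on the arc, and the slope of $ab$ lies strictly between the slopes of the tangents at $a$ and $b$. Hence, $g'(0)$ and $g'(1)$ are nonzero and have opposite signs. It follows that $g$ has an even number of roots in $(0,1)$, counted with multiplicity. Since $\deg g\le3$, it has none.
\end{proof}

Let $\Gamma$ be a non-degenerate real conic and let $Z$ be a line that meets it at two distinct real points, possibly at infinity. There are real projective coordinates in which $\Gamma=\{(1:t:t^2)\}$ and these two points are $t=0$ and $t=\infty$. We say that $t$ is a \emph{coordinate adapted to $Z$}. Coordinates that are adapted to two different lines are related by a real M\"obius map.

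\begin{lemma}\label{le:conic}
Let $a,b\in\Gamma\setminus Z$ be distinct. Then the point where the line $ab$ meets $Z$ determines the product $t(a)t(b)$, and is determined by it.
\end{lemma}
\begin{proof}
The line $Z$ consists of the points with middle coordinate zero. The line through $(1:t:t^2)$ and $(1:t':t'^2)$ meets it at $(1:0:-tt')$.
\end{proof}

For example, let $\Gamma$ be a circle and take the points with $t=2^i$ and $t=-2^j$, for $1\le i,j\le n$. The $n^2$ segments between the two groups cross $Z$ at only $2n-1$ points.

We now turn to an arbitrary set $P$ in convex position. An \emph{interval} is a set of consecutive points of $P$, ordered counterclockwise. A tuple of points of an interval is \emph{$K$-short} if it is strictly increasing and the positions of its first and last points differ by at most $K$.

\begin{lemma}\label{le:short}
Let $Q$ block a set $P$ of at most $n$ points in convex position. Let $A,B$ be disjoint intervals of $P$ with $|A||B|\ge24|Q|$, and set $K=24n|Q|/(|A||B|)$. Then there are at least $|A||B|/12$ triples $(x,y,q)$ such that $x=(a_1,\ldots,a_5)\in A^5$ and $y=(b_1,\ldots,b_5)\in B^5$ are $K$-short and $q\in Q$ lies on all five open segments $a_ib_i$. In such a triple, any two of $x,y,q$ determine the third.
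\end{lemma}
\begin{proof}
Fix $q\in Q$ and consider the segments between $A$ and $B$ that it blocks. Every two of them cross. Thus, when we list them in the order of their endpoints in $A$, their endpoints in $B$ also increase. Split this list into consecutive groups of five, discarding at most four segments. Over all $q$, this gives at least $(|A||B|-4|Q|)/5\ge|A||B|/6$ groups.

The groups of one point $q$ occupy disjoint ranges of positions. Hence, at most $n/K$ of them fail to be $K$-short in $A$, and the same holds for $B$. Discarding these removes at most $2n|Q|/K=|A||B|/12$ groups. The last assertion holds because no three points of $P$ are collinear.
\end{proof}

\section{Two derivative tests}\label{sec:tests}

We begin with Lemma \ref{le:perspective}. For $v,w\in\C^2$, we write $v\wedge w$ for the determinant of $v$ and $w$.

\vspace{2mm}
\noindent{\bf Lemma \ref{le:perspective}.}
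\emph{Let $(V,W,Z)$ be a perspective family.\\[1mm]
(a) At least one of the ten maps $a_i:V\to\C^2$ and $b_i:W\to\C^2$ is not dominant.\\[1mm]
(b) If none of the five maps $a_i$ is dominant, then $Z$ is a curve.}

\begin{proof}
For generic $(x,y)$, we may write $q-b_i=\lambda_i(q-a_i)$ with $\lambda_i\neq0,1$. We differentiate the identity $(a_i-b_i)\wedge(q-b_i)=0$ with respect to $x$, keeping $y$ fixed. Since $a_i-b_i=(\lambda_i-1)(q-a_i)$, we obtain
\[
(q-a_i)\wedge da_i=\kappa_i\,(q-a_i)\wedge dq,\qquad\text{where }\kappa_i=(\lambda_i-1)/\lambda_i\neq0.
\]
By the dominance of $(y,q)$, the differential $dq$ in this equation has rank $\dim Z$.

Fix a generic $x\in V$, and let $T^*$ be the cotangent space of $V$ at $x$. Define linear maps $\psi_i:\C^2\to T^*$ by $\psi_i(v)=v\wedge da_i$. These maps depend only on $x$. By the dominance of $(x,q)$, for generic $q\in Z$ there exist nonzero scalars $\kappa_i$ and a linear map $M:\C^2\to T^*$ of rank $\dim Z$, such that
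\begin{equation}\label{eq:main}
\psi_i(q-a_i)=\kappa_i\,M(q-a_i)\qquad\text{for }1\le i\le5.
\end{equation}
We set $[ij]=(q-a_i)\wedge(q-a_j)$. As a polynomial in $q$, this has degree one and vanishes on the line $a_ia_j$.

\parag{Part (b).} Here each $\psi_i$ has rank at most one. Assume that $Z=\C^2$. Then $M$ is injective, so \eqref{eq:main} shows that the four directions $q-a_1,\ldots,q-a_4$ have the same cross-ratio as the images of $\psi_1,\ldots,\psi_4$. These images do not depend on $q$. However, the cross-ratio $[12][34]/([13][24])$ is not constant, since no three of the $a_i$ are collinear. This contradiction proves (b).

\parag{Part (a): three lines that move along curves.} Assume that all ten maps are dominant. Then each $\psi_i$ is injective. We say that a pair $\{i,j\}$ is \emph{good} if $\psi_i(a_i-a_j)$ and $\psi_j(a_i-a_j)$ are proportional. These two forms measure the displacements of $a_i$ and $a_j$ across the line $\ell_{ij}=a_ia_j$. Thus, the pair is good exactly when the map $x\mapsto\ell_{ij}$ has rank at most one at $x$.

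Choose a linear map $\pi:T^*\to\C^2$ such that every $\pi\psi_i$ is invertible and, for each pair that is not good, the two forms above have independent images. A generic $\pi$ has these properties. We set
\[
\langle ij\rangle=\pi\psi_i(q-a_i)\wedge\pi\psi_j(q-a_j).
\]
This is a polynomial in $q$ of degree at most two that vanishes at $a_i$ and $a_j$. It is not the zero polynomial, since its gradient at $a_i$ is nonzero. If $[ij]$ divides $\langle ij\rangle$, then evaluating at a third point of $\ell_{ij}$ shows that $\{i,j\}$ is good. In particular, $\{i,j\}$ is good if $\langle ij\rangle$ has a linear factor that vanishes at neither $a_i$ nor $a_j$, because the other factor must then be a multiple of $[ij]$. By \eqref{eq:main}, every generic $q\in Z$ satisfies
\begin{equation}\label{eq:bracket}
\langle ij\rangle=\kappa_i\kappa_j\det(\pi M)\,[ij].
\end{equation}

First assume that $Z$ is a curve. Then $\det(\pi M)=0$, so $\langle ij\rangle$ vanishes on $Z$. Since $x$ is generic and $a_i,a_j$ are dominant, $Z$ contains neither $a_i$ nor $a_j$. Thus, $Z$ is a proper component of the zero set of $\langle ij\rangle$, so it is a line. We conclude that every pair is good.

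Next assume that $Z=\C^2$. Then \eqref{eq:bracket} implies the polynomial identity
\[
\langle12\rangle\langle34\rangle[13][24]=\langle13\rangle\langle24\rangle[12][34].
\]
Hence, $[12]$ divides $\langle12\rangle$ or $\langle34\rangle$, so one of the pairs $\{1,2\}$ and $\{3,4\}$ is good. The same holds for any two disjoint pairs. The pairs that are not good therefore form a star or a triangle.

In both cases, three of the five indices are pairwise good. Since $V$ is irreducible and the rank condition is closed, the same three indices work for every generic $x$. We may assume that they are $1,2,3$. By (P3), the lines $\ell_{12},\ell_{23},\ell_{31}$ then trace irreducible curves $\Lambda_{12},\Lambda_{23},\Lambda_{31}$ in the dual projective plane, each of degree at least two.

\parag{Part (a): the contradiction.} We identify a line with an affine function that vanishes on it, up to scaling. For generic $y\in W$, we define a rational function on $\Lambda_{ij}$ by $R^y_{ij}(\ell)=\ell(b_i)/\ell(b_j)$. It is not constant, since $\Lambda_{ij}$ is not a line. From $b_i=(1-\lambda_i)q+\lambda_ia_i$, we get that $R^y_{ij}(\ell_{ij})=(1-\lambda_i)/(1-\lambda_j)$. Thus,
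\[
R^y_{12}(\ell_{12})\,R^y_{23}(\ell_{23})\,R^y_{31}(\ell_{31})=1.
\]
The nonzero forms $\omega^y_{ij}=d\log R^y_{ij}(\ell_{ij})$ on $V$ therefore satisfy $\omega^y_{12}+\omega^y_{23}+\omega^y_{31}=0$. Since $a_1=\ell_{12}\cap\ell_{31}$ is dominant, so is the map $(\ell_{12},\ell_{31}):V\to\Lambda_{12}\times\Lambda_{31}$. In particular, $\omega^y_{12}$ and $\omega^y_{31}$ are independent.

Fix $y$ and consider another generic $y'=(b_1',\ldots,b_5')\in W$. We have $\omega^{y'}_{ij}=g_{ij}(\ell_{ij})\,\omega^y_{ij}$, for nonzero rational functions $g_{ij}$ on $\Lambda_{ij}$. Both triples of forms sum to zero, so $g_{12}(\ell_{12})=g_{23}(\ell_{23})=g_{31}(\ell_{31})$. By the dominance of $(\ell_{12},\ell_{31})$, the function $g_{12}$ is constant. The poles of $d\log R$ are the zeros and poles of $R$. Thus, on the normalization of $\Lambda_{12}$, every zero of $R^{y'}_{12}$ is a zero or a pole of $R^y_{12}$. These zeros and poles correspond to a finite set of lines that does not depend on $y'$.

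Since $b_1'$ is a generic point of the plane and $\deg\Lambda_{12}\ge2$, at least two distinct lines of $\Lambda_{12}$ pass through $b'_1$. One of them misses $b_2'$, and so gives a zero of $R^{y'}_{12}$. Thus, $b_1'$ lies on one of finitely many fixed lines. This contradicts the dominance of $b_1$.
\end{proof}

The second test shows that a set cannot have multiplicative structure in two essentially different coordinates. Estimates of this type are well known \cite{ENR}. We include the short proof by the method of \cite{ALPSV}.

\begin{lemma}\label{le:two}
Let $f$ be a real M\"obius map with a zero or a pole outside $\{0,\infty\}$. Let $X\subset\R\setminus\{0\}$ be a finite set on which $f$ is finite and nonzero. If $|X\cdot X|\le N$ and $|f(X)\cdot f(X)|\le N$, then $|X|^2=O(N^{11/6})$.
\end{lemma}
\begin{proof}
Set $\rho(s,u)=f(s)f(u/s)$ and $h(s)=sf'(s)/f(s)$. By assumption, $h$ has a pole, so it is not constant. Logarithmic differentiation gives $s\rho_s/\rho=h(s)-h(u/s)$ and $u\rho_u/\rho=h(u/s)$. Thus, $\rho$ depends on both variables, and
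\begin{equation}\label{eq:ratio}
\frac{\rho_s}{\rho_u}=\frac us\cdot\frac{h(s)-h(u/s)}{h(u/s)}.
\end{equation}
The graph of $\rho$ is defined by an irreducible polynomial of bounded degree, to which Theorem \ref{th:ES} applies. The graph contains the $|X|^2$ points $(s,ss',f(s)f(s'))$ with $s,s'\in X$, so case (i) gives the asserted bound.

In case (ii), we have $\rho_s/\rho_u=\varphi_1'(s)/\varphi_2'(u)$ on an open set. The rational function $R=\rho_s/\rho_u$ then satisfies $R(s,u)R(s',u')=R(s,u')R(s',u)$ identically. Hence, $R(s,u)=r_1(s)r_2(u)$ for nonzero rational functions $r_1,r_2$. Such a product is nonzero at a generic point of the parabola $u=s^2$, while \eqref{eq:ratio} vanishes there. Thus, case (ii) cannot occur.
\end{proof}

\section{Convex sets with few blockers}\label{sec:construction}

For reals $a<x<b$, the point with abscissa $x$ on the segment between $(a,a^2)$ and $(b,b^2)$ is
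\begin{equation}\label{eq:blocker}
\big(x,\ x^2+(x-a)(b-x)\big).
\end{equation}
We will take $a,b,x$ to be algebraic integers, and choose $x$ close to $a$ so that $(x-a)(b-x)$ is divisible by a fixed integer $m$. Modulo each prime ideal dividing $m$, we may have either $x\equiv a$ or $x\equiv b$. This freedom produces the saving.

We rely on the following consequence of the Golod--Shafarevich theorem (see \cite{Alon,HMR} and \cite[Chapter 11]{Koch}).

\begin{theorem}\label{th:tower}
For every $\eps>0$, there exist $\Delta\ge2$ and an integer $r\ge8$ with $\log\Delta\le\eps r$ that have the following property. For every $H$, there exist $r$ distinct primes larger than $H$ such that, for every power of two $d$, these primes split completely in some totally real field of degree $d$ and discriminant at most $\Delta^d$.
\end{theorem}

To obtain this form of the statement, let $\Delta$ be the product of the first $k$ odd primes and set $r=\lfloor k^2/10\rfloor$. Take $r$ primes larger than $H$ that split completely in the maximal totally real multiquadratic field unramified outside $\Delta$. Consider the maximal totally real pro-$2$ extension of $\mathbf Q$ that is unramified outside $\Delta$ and in which these $r$ primes split completely. Its Galois group has generator rank $k-1$ and relation rank at most $k+r+1$, so it is infinite for large $k$. It has subfields of every degree $2^j$. These are tamely ramified, so their root discriminants are at most $\Delta$, and $\log\Delta=O(k\log k)$.

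\parag{Parameters.} Fix a real Schwartz function $\phi$ on $\R$ with $\int\phi^2=1$, whose Fourier transform is supported in $[-1/2,1/2]$. Fix $\kappa\ge1$ with $\kappa^2\ge2\int s^2\phi(s)^2\,ds$. We apply Theorem \ref{th:tower} with $\eps$ so small that
\begin{equation}\label{eq:params}
L=6000\kappa^3\Delta^2\qquad\text{satisfies}\qquad e^{r/64}\ge108L\Delta^2.
\end{equation}
We take $H=2L\Delta$ and let $m$ be the product of the $r$ resulting primes. All of these quantities are absolute constants.

Consider a field of degree $d\ge2$ from Theorem \ref{th:tower}, with ring of integers $\OO$ and different $\mathfrak d$. We identify an element $z$ of the field with the vector $(z_1,\ldots,z_d)\in\R^d$ of its conjugates, and write $\|z\|$ for the Euclidean norm. Then $\OO$ is a lattice of covolume at most $\Delta^d$, and its dual lattice is $\mathfrak d^{-1}$. By considering norms, every nonzero $z\in\OO$ has $\|z\|_\infty\ge1$. Similarly, for every nonzero ideal $\mathfrak a\subset\OO$,
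\begin{equation}\label{eq:sep}
\|\eta\|_\infty\ge N(\mathfrak a)^{1/d}/\Delta\qquad\text{for all nonzero }\eta\in\mathfrak a\mathfrak d^{-1}.
\end{equation}

\begin{lemma}\label{le:count}
For $T,M\ge1$, every translate of the region $\{z:|z_1|\le T,\ \sum_{j\ge2}|z_j|\le dM\}$ contains at most $9^dTM^{d-1}$ points of $\OO$.
\end{lemma}
\begin{proof}
The open unit cubes centered at these points are disjoint. They lie in a region of the same shape with parameters $3T/2$ and $3M/2$. Its volume is $3T(3dM)^{d-1}/(d-1)!\le(3e)^dTM^{d-1}$.
\end{proof}

\begin{lemma}\label{le:roots}
For all but a fraction $\beta=18(3L\Delta e^{-r/64})^d$ of the classes $D\in\OO/m\OO$, there exists $u\in\OO$ such that
\[
u(D-u)\in m\OO,\qquad u_1>0,\qquad\text{and}\qquad\|u\|\le2\kappa\sqrt d\,m/L.
\]
\end{lemma}
\begin{proof}
The ideal $m\OO$ is a product of $rd$ distinct prime ideals, each of norm larger than $H$. For a set $S$ of these primes, let $e_S\in\OO$ be $1$ modulo the primes of $S$ and $0$ modulo the others. Every $u\equiv e_SD\pmod m$ satisfies $u(D-u)\in m\OO$. It remains to find $S$ for which this class has a suitable representative.

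For two independent uniformly random sets $S,S'$, Hoeffding's inequality shows that $|S\setminus S'|<rd/8$ with probability at most $e^{-rd/32}$. By the union bound, there is a family $\mathcal S$ of $\lfloor e^{rd/64}\rfloor\ge2$ sets such that $|S\setminus S'|\ge d$ for all distinct $S,S'\in\mathcal S$. In particular, each of these sets has at least $d$ elements.

We detect small representatives with the function
\[
G_0(v)=\Big(1-\frac{\|v\|^2}{\kappa^2d}\Big)\prod_{j=1}^d\phi(v_j)^2.
\]
It satisfies $\int G_0\ge1/2$ and $\int|G_0|\le3/2$, and its Fourier transform is supported in $[-1,1]^d$. Set $G(u)=G_0\big(Lu/m-(\kappa\sqrt d,0,\ldots,0)\big)$. If $G(u)>0$, then $u_1>0$ and $\|u\|\le2\kappa\sqrt d\,m/L$. By Poisson summation, a positive multiple of $\sum_{v\in u+m\OO}G(v)$ equals
\[
\Phi(u)=1+\sum_\eta c_\eta\,e^{2\pi i\,\mathrm{Tr}(\eta u)/m},\qquad|c_\eta|\le3,
\]
where $\eta$ ranges over the nonzero elements of $\mathfrak d^{-1}$ with $\|\eta\|_\infty\le L$. By \eqref{eq:sep}, there are at most $(3L\Delta)^d$ such elements. If $X(D)=\sum_{S\in\mathcal S}\Phi(e_SD)$ is positive, then the required $u$ exists.

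We claim that the characters $D\mapsto e^{2\pi i\,\mathrm{Tr}(\eta e_SD)/m}$ of $\OO/m\OO$ are nontrivial and distinct, as the pair $(S,\eta)$ varies. Let $\mathfrak a_S$ be the product of the primes of $S$. When $|S|\ge d$, it follows from \eqref{eq:sep} that every nonzero element of $\mathfrak a_S\mathfrak d^{-1}$ has a coordinate of absolute value larger than $H/\Delta=2L$. If the character of $(S,\eta)$ is trivial, then $\eta\in\mathfrak a_S\mathfrak d^{-1}$, which is impossible. Assume that $(S,\eta)$ and $(S',\eta')$ give the same character, so $\eta e_S-\eta'e_{S'}\in m\mathfrak d^{-1}$. If $S\ne S'$, then $\eta\in\mathfrak a_{S\setminus S'}\mathfrak d^{-1}$, which is again impossible. If $S=S'$, then $\eta-\eta'\in\mathfrak a_S\mathfrak d^{-1}$, so $\eta=\eta'$. This proves the claim.

Thus, for a uniformly random class $D$, the variable $X(D)$ has mean $|\mathcal S|$ and variance at most $9|\mathcal S|(3L\Delta)^d$. By Chebyshev's inequality, $X(D)\le0$ with probability at most $9(3L\Delta)^d/|\mathcal S|\le\beta$.
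\end{proof}

We can now assemble the construction.

\vspace{2mm}
\noindent{\bf Theorem \ref{th:upper}.}
\emph{There exists $c>0$ such that, for every sufficiently large $n$, some set $P$ of $n$ points on the parabola $y=x^2$ satisfies $b(P)\le n^{2-c}$.}

\begin{proof}
Let $d$ be the largest power of two with $(36m)^d\le n$. Define $T$ by $Tm^{d-1}=n\Delta^d$, and note that $T\ge m$. By averaging, some translate of the box $[0,T]\times[0,m]^{d-1}$ contains a set $A$ of $n$ points of $\OO$. We set $P=\{(a_1,a_1^2):a\in A\}$. The first conjugate determines an element of $\OO$, so $|P|=n$.

Consider $a,b\in A$ with $a_1<b_1$, and set $D=b-a$. Then $0<D_1\le T$ and $|D_j|\le m$ for $j\ge2$. Each $D$ arises from at most $n$ pairs. We distinguish three kinds of pairs, and block each pair of the first two kinds by its own midpoint.

\parag{Pairs with $D_1\le2\kappa\sqrt d\,m$.} By Lemma \ref{le:count}, there are at most $2\kappa\sqrt d\,(9m)^d$ such differences. They account for at most $2\kappa\sqrt d\,4^{-d}n^2$ pairs.

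\parag{Pairs whose class is exceptional in Lemma \ref{le:roots}.} There are at most $\beta m^d$ exceptional classes. After dividing by $m$, Lemma \ref{le:count} shows that each class contains at most $9^dT/m$ differences. By \eqref{eq:params}, the number of such pairs is at most $\beta(9\Delta)^dn^2\le18\cdot4^{-d}n^2$.

\parag{The remaining pairs.} Take $u$ from Lemma \ref{le:roots}, and set $x=a+u$ and $w=u(D-u)/m$. Both $x$ and $w$ belong to $\OO$. Since $0<u_1<D_1$, formula \eqref{eq:blocker} shows that the point $(x_1,x_1^2+mw_1)$ blocks the pair. It remains to count the possible values of $x$ and $w$.

Measured from the corner of the box, the first coordinate of $x$ is at most $T$, and the other coordinates have absolute values summing to at most $dm+\sqrt d\,\|u\|\le3\kappa dm$. By Lemma \ref{le:count}, there are at most $(27\kappa\Delta)^dn$ values of $x$. We also have $|w_1|\le2\kappa\sqrt d\,T$, and the Cauchy--Schwarz inequality gives
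\[
\sum_{j\ge2}|w_j|\le\frac{\|u\|\,(\sqrt d\,m+\|u\|)}m\le\frac{6\kappa^2dm}L.
\]
Since $m>L$, Lemma \ref{le:count} applies and gives at most $\sqrt d\,L\,(54\kappa^2\Delta/L)^dn$ values of $w$. The number of blockers used for these pairs is thus at most
\[
\sqrt d\,L\,\big(1458\kappa^3\Delta^2/L\big)^dn^2\le\sqrt d\,L\,4^{-d}n^2.
\]

In total, $b(P)=O(\sqrt d\,4^{-d}n^2)$, which is at most $2^{-d}n^2$ for large $n$. The maximality of $d$ implies that $n<(36m)^{2d}$. We may thus take $c=\log2/(2\log(36m))$.
\end{proof}

\section{Convex sets require many blockers}\label{sec:lower}

We prove Theorem \ref{th:lower} by contradiction, so this section deals with sequences of configurations. Every object depends on a parameter $n$ that tends to infinity, and we pass to subsequences freely. A quantity is \emph{bounded} if it is bounded independently of $n$.

We say that $P$ is \emph{cheaply blocked} by $Q$ if $P$ is in convex position, $Q$ blocks $P$, and
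\[
n^{1-o(1)}\le|P|\le n,\qquad|Q|\le n^{1+o(1)}.
\]
Every subset of $P$ of size $n^{1-o(1)}$ is then also cheaply blocked by $Q$.

\begin{lemma}\label{le:curves}
Let $P$ be cheaply blocked by $Q$. The following hold along a subsequence.\\[1mm]
(a) Some irreducible curve of bounded degree contains $n^{1-o(1)}$ points of $P$.\\[1mm]
(b) If $P$ lies on a curve of bounded degree, then there is an irreducible curve $Z$ of bounded degree such that $n^{2-o(1)}$ open segments between points of $P$ contain a point of $Q\cap Z$.
\end{lemma}
\begin{proof}
Split $P$ into two intervals of nearly equal size. Lemma \ref{le:short} gives a set $E$ of $n^{2-o(1)}$ triples $(x,y,q)$, with $K=n^{o(1)}$. Each point of $P$ belongs to at most $n^{o(1)}$ short tuples. Thus, each of $x,y,q$ takes at most $N$ values, for some $N=n^{1+o(1)}$.

\parag{Choosing the varieties.} Consider all choices of a subsequence and of irreducible varieties $V,W\subset(\C^2)^5$ and $Z\subset\C^2$, of bounded complexity and constant dimensions, such that $V\times W\times Z$ contains $n^{2-o(1)}$ triples of $E$. The ambient spaces are one such choice. Take a choice that minimizes $\dim V+\dim W+\dim Z$, and discard the other triples.

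Set $\tau=|E|/(6N)=n^{1-o(1)}$. As long as some value of $x$, $y$, or $q$ occurs in fewer than $\tau$ triples, delete these triples. At least half of $E$ survives. Let $\mathcal X,\mathcal Y,\mathcal Q$ be the sets of values that still occur. Since any two entries of a triple determine the third, each of these sets has size at least $\tau$.

For every fixed $D$, there exists $\delta>0$ with the following property, for large $n$. A polynomial of degree at most $D$ that does not vanish identically on $V$ has at most $n^{1-\delta}$ zeros in $\mathcal X$. Otherwise, along a subsequence, such a polynomial would have $n^{1-o(1)}$ zeros in $\mathcal X$. One irreducible component of its zero set in $V$ would then account for $n^{2-o(1)}$ triples, contradicting minimality. The same holds for $W$ and $\mathcal Y$, and for $Z$ and $\mathcal Q$.

Let $g$ be a polynomial of degree at most $D$ that does not vanish identically on $V\times W$. Choose $y_0\in W$ such that $g(\cdot,y_0)$ does not vanish identically on $V$. For all but $n^{1-\delta}$ elements $x\in\mathcal X$, we have $g(x,y_0)\neq0$, and then $g(x,\cdot)$ has at most $n^{1-\delta}$ zeros in $\mathcal Y$. Thus, $g$ has at most $2n^{1-\delta}N<|E|$ zeros in $\mathcal X\times\mathcal Y$. We conclude:
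\begin{quote}
$(*)$ A polynomial of bounded degree that vanishes at $(x,y)$ for every triple of $E$ vanishes on $V\times W$. The same holds for $(x,q)$ and $V\times Z$, and for $(y,q)$ and $W\times Z$.
\end{quote}

\parag{The varieties form a perspective family.} Each $q$ occurs in at most $n$ triples, so $Z$ is not a point. Concurrency of three lines $a_ib_i$ is a polynomial condition on $(x,y)$, so by $(*)$ it holds on $V\times W$. The rational map $q(x,y)=a_1b_1\cap a_2b_2$ is defined at all pairs from $E$. Applying $(*)$ to the equations of $Z$, with denominators cleared, shows that it maps $V\times W$ to $Z$. The remaining conditions of (P1) are open and hold on $E$, so they hold generically.

The closure of the image of $(x,y)\mapsto(x,q)$ has bounded complexity and contains every pair $(x,q)$ from $E$. By $(*)$, it equals $V\times Z$. The same argument applies to $(y,q)$, which gives (P2).

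Since $|\mathcal X|\ge n^{1-o(1)}$ and $K=n^{o(1)}$, there are three tuples in $\mathcal X$ with disjoint ranges of positions. For $i\neq j$, their three lines $a_ia_j$ contain sides of a convex hexagon. No point of the projective plane lies on three such lines, which gives (P3).

\parag{Applying the derivative test.} By Lemma \ref{le:perspective}(a), one of the maps $a_i$ or $b_i$ is not dominant. This map takes $n^{1-o(1)}$ distinct values on $E$, all in $P$. The closure of its image is therefore an irreducible curve as required in (a).

If $P$ lies on a curve of bounded degree, then $(*)$ shows that no $a_i$ is dominant. By Lemma \ref{le:perspective}(b), $Z$ is a curve. Each triple of $E$ gives a segment $a_1b_1$ that contains a point of $Q\cap Z$, and each segment arises $n^{o(1)}$ times. This proves (b).
\end{proof}

With both the points and the blockers on curves, we can identify the exceptional configuration.

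\begin{lemma}\label{le:structure}
Let $P$ be cheaply blocked and contained in a convex arc $\gamma$ of an irreducible curve $\Gamma$ of bounded degree. Along a subsequence, $\Gamma$ is a conic and there is a real line $Z$ with the following properties.\\[1mm]
(a) The line $Z$ crosses $\gamma$ strictly between two points of $P$.\\[1mm]
(b) For a coordinate $t$ adapted to $Z$, there exists $P'\subset P\setminus Z$ such that $|P'|\ge n^{1-o(1)}$ and $|t(P')\cdot t(P')|\le n^{1+o(1)}$.
\end{lemma}
\begin{proof}
Let $Q$ be the blocking set and take $Z$ from Lemma \ref{le:curves}(b). Then $P\times P\times(Q\cap Z)$ contains $n^{2-o(1)}$ collinear triples of distinct points. By Theorem \ref{th:triples}, $\Gamma\cup Z$ lies in a curve of degree at most three. Lemma \ref{le:cubic} shows that $Z\ne\Gamma$. Since $\Gamma$ is not a line, it is a conic and $Z$ is a line. This line is real, since it contains more than one real point.

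At most $2n$ segments have an endpoint on $Z$. Thus, $Z$ crosses $n^{2-o(1)}$ segments whose endpoints lie on opposite sides of it, each at a point of $Q$. This gives (a), and shows that $Z$ meets the projective closure of $\Gamma$ at two distinct real points. By Lemma \ref{le:conic}, the endpoints of these segments give at most $|Q|$ distinct products $t(a)t(b)$. Theorem \ref{th:BSG} now gives (b).
\end{proof}

Two applications of this lemma complete the proof.

\vspace{2mm}
\noindent{\bf Theorem \ref{th:lower}.}
\emph{There exists $c>0$ such that $\bc(n)\ge n^{1+c}$ for every sufficiently large $n$.}

\begin{proof}
Assume that no such $c$ exists. Then there is a sequence of cheaply blocked sets $P$. By Lemma \ref{le:curves}(a), we may assume that $P$ lies on an irreducible curve $\Gamma$ of bounded degree. This curve is not a line. It has more than $(\deg\Gamma)^2$ real points, so by B\'ezout's theorem it equals its complex conjugate and is defined by a real polynomial. After passing to a constant fraction of $P$, we may assume that $P$ lies on one convex arc $\gamma$ of $\Gamma$.

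Lemma \ref{le:structure} shows that $\Gamma$ is a conic, and provides a line $Z$, a coordinate $t$, and a subset $P'$. The set $\gamma\setminus Z$ has at most three components. After passing to a third of $P'$, we may assume that $P'$ lies in one component $\gamma'$.

The set $P'$ is cheaply blocked, so Lemma \ref{le:structure} applies to it as well. It provides a line $Z'$, a coordinate $t'$, and a subset $P''\subset P'$. The line $Z'$ meets $\gamma$ between two points of $P'$, and so at a point of $\gamma'$. At this point, $t'\in\{0,\infty\}$ while $t\notin\{0,\infty\}$. Thus, $t'=f(t)$ for a real M\"obius map $f$ with a zero or a pole outside $\{0,\infty\}$.

The set $X=t(P'')$ satisfies
\[
|X|\ge n^{1-o(1)},\qquad|X\cdot X|\le n^{1+o(1)},\qquad|f(X)\cdot f(X)|\le n^{1+o(1)}.
\]
Lemma \ref{le:two} then gives $n^{2-o(1)}\le n^{11/6+o(1)}$, a contradiction.
\end{proof}

\begin{thebibliography}{99}\small\setlength{\itemsep}{1pt}

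\bibitem{ALPSV} T.~Aldape, J.~Liu, G.~Pylypovych, A.~Sheffer, and M.-Q.~Vo, Distinct distances in $\R^3$ between quadratic and orthogonal curves, arXiv:2303.10229.

\bibitem{Alon} N.~Alon, T.~F.~Bloom, W.~T.~Gowers, D.~Litt, W.~Sawin, A.~Shankar, J.~Tsimerman, V.~Wang, and M.~M.~Wood, Remarks on the disproof of the unit distance conjecture, arXiv:2605.20695.

\bibitem{BGT} E.~Breuillard, B.~Green, and T.~Tao, Approximate subgroups of linear groups, \emph{Geom. Funct. Anal.} {\bf 21} (2011), 774--819.

\bibitem{DPT} A.~Dumitrescu, J.~Pach, and G.~T\'oth, A note on blocking visibility between points, \emph{Geombinatorics} {\bf 19} (2009), 67--73.

\bibitem{ENR} G.~Elekes, M.~B.~Nathanson, and I.~Z.~Ruzsa, Convexity and sumsets, \emph{J. Number Theory} {\bf 83} (2000), 194--201.

\bibitem{ER} G.~Elekes and L.~R\'onyai, A combinatorial problem on polynomials and rational functions, \emph{J. Combin. Theory Ser. A} {\bf 89} (2000), 1--20.

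\bibitem{ES12} G.~Elekes and E.~Szab\'o, How to find groups? (and how to use them in Erd\H os geometry?), \emph{Combinatorica} {\bf 32} (2012), 537--571.

\bibitem{ES13} G.~Elekes and E.~Szab\'o, On triple lines and cubic curves: the orchard problem revisited, arXiv:1302.5777.

\bibitem{EFF} P.~Erd\H os, P.~Fishburn, and Z.~F\"uredi, Midpoints of diagonals of convex $n$-gons, \emph{SIAM J. Discrete Math.} {\bf 4} (1991), 329--341.

\bibitem{HMR} F.~Hajir, C.~Maire, and R.~Ramakrishna, Cutting towers of number fields, \emph{Ann. Math. Qu\'e.} {\bf 45} (2021), 321--345.

\bibitem{Koch} H.~Koch, \emph{Galois Theory of $p$-Extensions}, Springer, 2002.

\bibitem{KPR} S.~V.~Konyagin, J.~Passant, and M.~Rudnev, On distinct angles in the plane, arXiv:2402.15484.

\bibitem{Mat} J.~Matou\v{s}ek, Blocking visibility for points in general position, \emph{Discrete Comput. Geom.} {\bf 42} (2009), 219--223.

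\bibitem{OAI} OpenAI, Planar point sets with many unit distances, manuscript, 2026.

\bibitem{Pach} J.~Pach, Midpoints of segments induced by a point set, \emph{Geombinatorics} {\bf 13} (2003), 98--105.

\bibitem{Poh} C.~Pohoata, Split primes and the Elekes--R\'onyai problem, arXiv:2606.13619.

\bibitem{PR} B.~Poonen and M.~Rubinstein, The number of intersection points made by the diagonals of a regular polygon, \emph{SIAM J. Discrete Math.} {\bf 11} (1998), 135--156.

\bibitem{PW} A.~P\'or and D.~R.~Wood, On visibility and blockers, \emph{J. Comput. Geom.} {\bf 1} (2010), 29--40.

\bibitem{RSdZ} O.~E.~Raz, M.~Sharir, and F.~de Zeeuw, Polynomials vanishing on Cartesian products: the Elekes--Szab\'o theorem revisited, \emph{Duke Math. J.} {\bf 165} (2016), 3517--3566.

\bibitem{Sol} J.~Solymosi, On the structure of pointsets with many collinear triples, \emph{Discrete Comput. Geom.} (2024).

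\bibitem{SZ} J.~Solymosi and J.~Zahl, Improved Elekes--Szab\'o type estimates using proximity, \emph{J. Combin. Theory Ser. A} {\bf 201} (2024), 105813.

\bibitem{TV} T.~Tao and V.~Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
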